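\documentclass{amsart}
\usepackage{amsfonts}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bl}{\mathbf{l}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\uo}{\mathbf{u}_{\mathrm{out}}}

\begin{document}
\title{Steady Ricci solitons with exponential curvature decay}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct complete four-dimensional steady gradient Ricci solitons with exponential curvature decay and holonomy $SO(4)$. Every flat three-torus is the cross section at infinity of such solitons, and for each torus their Euler characteristics take all positive even values. Thus, in the exponential case of the curvature dichotomy, a steady soliton need not be locally K\"ahler and its asymptotic cylinder does not bound its topology. As an application, we obtain a simply connected four-dimensional steady soliton with positive scalar curvature, bounded geometry and infinite second Betti number.
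\end{abstract}

\maketitle

\section{Introduction}

On a complete Riemannian manifold $(M^n,g)$, consider the steady gradient Ricci soliton equation
\begin{equation*}
\mathrm{Ric}+\mathrm{Hess}(f)=0.
\end{equation*}
By an identity of Hamilton, the scalar curvature $S$ of a solution satisfies
\begin{equation*}
S+|\nabla f|^2=\varepsilon^2
\end{equation*}
for a constant $\varepsilon\geq 0$. Let $r$ be the distance to a fixed point. In this paper, we show that the solitons whose curvature decays faster than $r^{-1}$ form a much larger class than the known examples suggest.

The curvature of the Bryant soliton decays like $r^{-1}$, and that of Hamilton's cigar decays exponentially. Using their estimates for the Poisson equation, Munteanu, Sung and Wang \cite{MSW} found a gap between these two rates.

\begin{theorem}\label{TMSW}
(Munteanu-Sung-Wang) Let $(M^n,g,f)$ be a steady gradient Ricci soliton with $\varepsilon=1$. If $f$ is bounded above and $r|\mathrm{Rm}|\to 0$ at infinity, then
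\begin{equation*}
|\mathrm{Rm}|\leq C(1+r)^{3(n+1)}e^{-r}.
\end{equation*}
If $M$ is not flat, has nonnegative sectional curvature and $rS\to 0$, then it is a quotient of the product of the cigar and $\R^{n-2}$.
\end{theorem}

Chan \cite{Ch} removed the polynomial factor. It was asked in \cite{MSW}, with the classification of steady solitons in mind, whether the decay must be either linear or exponential. In dimension four there is the following answer \cite{CZ}.

\begin{theorem}
(Chan-Zhu) Let $(M^4,g,f)$ be a steady gradient Ricci soliton with $\varepsilon=1$, not Ricci flat, with $f$ proper and $S\leq C(1+r)^{-1}$. Then near infinity $|\mathrm{Rm}|$ is comparable either to $r^{-1}$ or to $e^{-r}$. In the second case, $M$ is asymptotic to a cylinder over a closed flat three-manifold.
\end{theorem}

It remains to understand the solitons in each case. In the linear case the geometry at infinity can determine the soliton, topology included. The following recent result \cite{CL} extends the work of Brendle \cite{B1,B2} and assumes no sign on the curvature.

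\begin{theorem}
(Chan-Lai) For $n\geq 4$, a steady gradient Ricci soliton whose curvature rescalings at infinity converge to the round cylinder $\R\times S^{n-1}$ is the Bryant soliton up to scaling.
\end{theorem}

In the exponential case, there are rigidity theorems under sign conditions on the curvature \cite{D,DZ,MSW,CZ}, and the structure of the end is studied further in \cite{H}. To our knowledge, all examples found so far come from two sources. One is the product of the cigar with a Ricci flat manifold. The other is Sch\"afer's family \cite{S} of K\"ahler solitons on crepant resolutions of quotients of such products. They all have reduced holonomy, and in dimension four they are all locally K\"ahler. One may therefore ask whether exponential decay forces a special local structure, or at least whether the cylinder at infinity controls the topology. We show that both answers are negative.

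For $m\geq 1$, the connected sum of $m-1$ copies of $S^2\times S^2$ carries an action of $\T^2$ whose orbit space is a polygon with $2m$ sides, over which the two coordinate circles collapse alternately \cite{OR}. Let $M_m$ be the complement of a free orbit. It has Euler characteristic $2m$, and $M_1$ is the complement of an unknotted torus in $S^4$. We say that a soliton is asymptotic to $\R\times N$ if outside a compact set it is diffeomorphic to $(t_0,\infty)\times N$, with $g-dt^2-g_N$ and all its derivatives $O(e^{-\varepsilon t})$.

\begin{theorem}\label{main}
Let $N$ be any flat three-torus and $m$ any positive integer. Then $M_m$ carries infinitely many pairwise non-isometric complete steady gradient Ricci solitons with the following properties.

(i) The soliton is asymptotic to $\R\times N$.

(ii) The potential $f$ tends to $-\infty$ at infinity, and for some $C>0$,
\begin{equation*}
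S\geq C^{-1}e^{-\varepsilon r}\quad\text{and}\quad |\mathrm{Rm}|\leq Ce^{-\varepsilon r}.
\end{equation*}

(iii) The restricted holonomy group is $SO(4)$. In particular, the soliton is neither locally K\"ahler nor locally a product.

For $n\geq 5$ and any flat torus $N$ of dimension $n-1$, the manifold $M_m\times\T^{n-4}$ carries infinitely many pairwise non-isometric complete steady gradient Ricci solitons satisfying (i) and (ii).
\end{theorem}

The restriction $n\geq 4$ is necessary. Three-dimensional steady solitons have nonnegative sectional curvature \cite{C}, so the second part of Theorem \ref{TMSW} applies to them. Passing to the universal cover gives the following.

\begin{corollary}\label{cor}
There is a complete simply connected four-dimensional steady gradient Ricci soliton with positive scalar curvature, bounded curvature, injectivity radius bounded below and infinite second Betti number.
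\end{corollary}

We note the limits of these results. They do not classify the exponential case. The constant $\varepsilon$ is determined by the construction and is not prescribed. The solitons are collapsed, so they are not finite time singularity models of closed flows. For $n\geq5$ they are locally products.

The main step is the construction of solitons on $M_1$ asymptotic to thin tori. We say that a basis of a Euclidean plane has shape $(\omega_*,A_*)\in\R^2$ if its Gram matrix is proportional to that of $e^{2\omega_*}(d\theta_1+A_*d\theta_2)^2+d\theta_2^2$.

\begin{theorem}\label{thin}
For each compact set $\mathcal{C}\subset\R^2$ there are $\ell_0,C>0$ with the following property. If $(\omega_*,A_*)\in\mathcal{C}$ and $0<\ell<\ell_0$, then $M_1$ carries a complete $\T^2$-invariant steady gradient Ricci soliton satisfying (ii) and (iii), with $0<\varepsilon^2\leq C\ell^{2/3}$. It is asymptotic to the cylinder over the Riemannian product of a circle of length $\ell$ and a flat $\T^2$-orbit of area one, in which the coordinate circles form a basis of shape $(\omega_*,A_*)$.
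\end{theorem}

The proof is by gluing. There are explicit steady solitons on $(0,\infty)\times\T^3$, known in string theory from the work of Mueller \cite{Mu}, that are cylindrical at one end and singular at the other. We resolve the singularity with the periodic Schwarzschild metric of Myers \cite{My} and Korotkin and Nicolai \cite{KN}, in the complete Riemannian form studied in \cite{KRWY}. Gluing a Ricci flat manifold into a singular soliton was used by Biquard and Macbeth \cite{BM} in the K\"ahler setting, where the singularity is an orbifold point. Here the singularity is a whole end, and there is no K\"ahler potential.

Instead, we use the classical conformal gauge on the orbit space of $\T^2$. In this gauge the linearized equations form a triangular system of Poisson equations, which can be inverted directly. One obstruction and two constraint equations remain, and a holomorphic quadratic differential shows that they hold automatically. Theorem \ref{main} then follows by changing the circles that are filled in, a device used by Anderson \cite{A} for asymptotically hyperbolic Einstein metrics.

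\section{Solitons with torus symmetry}

In this section, we reduce the soliton equation to a system on a surface and describe the two families of explicit solutions to be glued. Consider
\begin{equation}\label{ansatz}
\begin{split}
g&=e^{2\lambda}(dx^2+dy^2)+e^{2u_1}(d\theta_1+A\,d\theta_2)^2+e^{2u_2}d\theta_2^2,\\
f&=u_1+u_2-\log W,
\end{split}
\end{equation}
where $\bu=(\log W,u_1,u_2,A,\lambda)$ depends only on $z=x+iy$. From now on $\nabla$ and $\Delta$ refer to $dx^2+dy^2$, except in the expression $S+|\nabla f|^2$. Put $\omega=u_1-u_2$ and $Q=e^{2\omega}|\nabla A|^2$. For a constant $\varepsilon\geq0$, define $E=(E_0,\dots,E_4)$ and $P$ by
\begin{align*}
E_0&=\Delta\log W+|\nabla\log W|^2-\varepsilon^2e^{2\lambda},\\
E_1&=\Delta u_1+\nabla\log W\cdot\nabla u_1-\tfrac12Q,\\
E_2&=\Delta u_2+\nabla\log W\cdot\nabla u_2+\tfrac12Q,\\
E_3&=\Delta A+\nabla(\log W+2\omega)\cdot\nabla A,\\
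E_4&=\Delta(2\lambda+\log W)+|\nabla u_1|^2+|\nabla u_2|^2+\tfrac12Q,\\
P&=W\left((\log W)_{zz}-2\lambda_z(\log W)_z+u_{1,z}^2+u_{2,z}^2+\tfrac12e^{2\omega}A_z^2\right).
\end{align*}

\begin{lemma}\label{red}
If $E_0=E_1=E_2=E_3=0$, then
\begin{equation}\label{bianchi}
P_{\bar z}=-\tfrac14E_4\,W_z.
\end{equation}
If also $E_4=0$ and $P=0$, then (\ref{ansatz}) solves the steady soliton equation with $S+|\nabla f|^2=\varepsilon^2$.
\end{lemma}

\begin{proof}
Let $G$ be the matrix of the metric on the torus fiber. Give the space of such matrices the metric
\begin{equation*}
\langle dG,dG\rangle=\tfrac14\mathrm{tr}\,(G^{-1}dG)^2=du_1^2+du_2^2+\tfrac12e^{2\omega}dA^2.
\end{equation*}
Then $E_1=E_2=E_3=0$ are the Euler-Lagrange equations of $\int W|\nabla G|^2$. They are equivalent to $\mathrm{div}(WG^{-1}\nabla G)=0$, and also to
\begin{equation*}
2WD_{\bar z}G_z+W_zG_{\bar z}+W_{\bar z}G_z=0,
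\end{equation*}
where $D$ is the pullback connection. Hence
\begin{equation}\label{hopf}
\partial_{\bar z}\left(W\langle G_z,G_z\rangle\right)=-\tfrac14W_z|\nabla G|^2.
\end{equation}
With $\Omega=e^{2\lambda}W$, we have $P=W_{zz}-(\log\Omega)_zW_z+W\langle G_z,G_z\rangle$, and $E_0=0$ reads $4W_{z\bar z}=\varepsilon^2\Omega$. So the $\bar z$-derivative of the first two terms of $P$ is $-\frac14W_z\Delta\log\Omega$. This proves (\ref{bianchi}).

By the standard curvature formulas for (\ref{ansatz}) (see \cite{L}), the tensor $\mathrm{Ric}+\mathrm{Hess}(f)$ has no mixed components. Its vertical part is
\begin{equation*}
-\tfrac12e^{-2\lambda}W^{-1}G\,\mathrm{div}(WG^{-1}\nabla G).
\end{equation*}
With $\bar g=e^{2\lambda}|dz|^2$, its horizontal part is
\begin{equation*}
\mathrm{Ric}(\bar g)-\mathrm{Hess}_{\bar g}(\log W)-\langle dG,dG\rangle,
\end{equation*}
which has trace $-e^{-2\lambda}E_4$ and $(2,0)$-part $-W^{-1}P\,dz^2$. This gives the soliton equation. On invariant functions the weighted Laplacian of $(g,f)$ is $\Delta_f=e^{-2\lambda}(\Delta+\nabla\log W\cdot\nabla)$. Therefore $S+|\nabla f|^2=-\Delta_ff=\varepsilon^2$.
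\end{proof}

The orbit space will be $\Sigma=[0,\infty)\times\R/2\pi\mathbb{Z}$. For $\beta$ close to $\frac12$, the two \emph{corners} $(0,\pm\pi\beta)$ divide $\partial\Sigma$ into the open arcs $I_1=\{|y|<\pi\beta\}$ and $I_2$. Near a corner we use the conformal coordinates $\eta_1,\eta_2\geq0$ given by
\begin{equation*}
x=\eta_1\eta_2,\qquad \pm y-\pi\beta=\tfrac12(\eta_1^2-\eta_2^2).
\end{equation*}
Then $\eta_i=0$ on $I_i$, and $|dz|^2=|\eta|^2(d\eta_1^2+d\eta_2^2)$ with $|\eta|^2=\eta_1^2+\eta_2^2$.

A function on $\Sigma$ is \emph{regular} of class $C^{j,\alpha}$ if it has that class after even reflection in $x$ near $I_1\cup I_2$, and in both $\eta_1$ and $\eta_2$ near the corners. Equivalently, it has that class when each reflected variable is read as the radius in a Euclidean space of any dimension. The operators $x^{-1}\partial_x$ and $\eta_i^{-1}\partial_{\eta_i}$, in their respective charts, map regular $C^{j+2,\alpha}$ functions boundedly to regular $C^{j,\alpha}$ functions.

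We identify the surfaces for $\beta=\frac12$ and $\beta=\frac12+b$ by the map $(x,y)\mapsto(x,y+b\,\vartheta(x,y))$. Here $\vartheta$ is smooth and even in $x$, equals $\pm\pi$ near $(0,\pm\frac\pi2)$, and vanishes for $x\geq1$. This map preserves regular functions.

The first family is the Ricci flat metric of \cite{My,KN}. Its asymptotic model is the Kasner solution
\begin{equation*}
\bk_\beta=\left(1,\ \beta,\ 1-\beta,\ 0,\ -\beta(1-\beta)\right)\log x,
\end{equation*}
which satisfies $E=0$ and $P=0$ with $\varepsilon=0$. We recall the construction in the form we need.

\begin{lemma}\label{KNlem}
There is a solution $\bu_\beta=(\log x,U_1,U_2,0,\lambda_0)$ of $E=0$ and $P=0$ with $\varepsilon=0$, depending smoothly on $\beta$, such that $U_1+U_2=\log x$ and the following hold.

(a) Near $I_i$, the functions $U_i-\log x$ and $\lambda_0$ are smooth and regular. Near a corner, so are $U_1-\log\eta_1$, $U_2-\log\eta_2$ and $\lambda_0+\log|\eta|$.

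(b) On $x\geq1$, the difference $\bu_\beta-\bk_\beta$ and all its derivatives in $x$, $y$ and $\beta$ are $O(e^{-x})$.
\end{lemma}

\begin{proof}
Let $K_0$ be the modified Bessel function and $F(x,y)=\sum_{k\geq1}(\pi k)^{-1}K_0(kx)\sin ky$. Set
\begin{equation*}
V=(\beta-\tfrac12)\log x+F(x,y-\pi\beta)-F(x,y+\pi\beta),
\end{equation*}
and $U_1=\frac12\log x+V$, $U_2=\frac12\log x-V$. Regard $x$ as the radius in $\R^2$. The Fourier series of the indicator function of $I_i$ shows that the Laplacian of $U_i$ on $\R^2\times S^1$ is $2\pi$ times the length measure on $I_i$. The same is true of $\log x$ near $I_i$ and of $\log\eta_i$ near a corner. The differences are therefore harmonic and axially symmetric, hence smooth functions of $(x^2,y)$.

The equation $P=0$ becomes
\begin{equation}\label{lam}
\lambda_{0,z}=-\frac1{8x}+2xV_z^2.
\end{equation}
The $\bar z$-derivative of the right side is real, as in (\ref{hopf}). So (\ref{lam}) prescribes a closed real one-form $d\lambda_0$. This form is invariant under $y\mapsto-y$, hence exact. Now $E_4=0$ by (\ref{bianchi}), and (b) holds for a suitable additive constant in $\lambda_0$.

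Near $I_1$ or $I_2$, write $V=\pm\frac12\log x+H$. Then $\lambda_{0,z}=\pm H_z+2xH_z^2$, so $\lambda_0$ is smooth and even in $x$. Near a corner, write $V=\frac12\log(\eta_1/\eta_2)+H$. The case $H=0$ is Euclidean space, where $\lambda_0=-\log|\eta|$. In general,
\begin{equation*}
(\lambda_0+\log|\eta|)_z=2xH_z\,\partial_z\log(\eta_1/\eta_2)+2xH_z^2.
\end{equation*}
Since $x\,d\log(\eta_1/\eta_2)=\eta_2d\eta_1-\eta_1d\eta_2$, the form $d(\lambda_0+\log|\eta|)$ is smooth in $(\eta_1,\eta_2)$ and invariant under both reflections. This proves (a).
\end{proof}

The second family does not depend on $y$. Fix real numbers $x_0$, $\gamma$, $A_0$, $T$ and a vector $\sigma=(\sigma_1,\sigma_2)$. Let $(\omega(s),A(s))$ be the geodesic of the hyperbolic metric $d\omega^2+e^{2\omega}dA^2$ starting at $(0,A_0)$ with velocity $\sigma$. Put
\begin{equation*}
\nu=\tfrac12(1+2\gamma)^2+\tfrac12|\sigma|^2,\quad p=\tfrac12(\nu-1),\quad q=\tfrac12(\nu+1),\quad\varepsilon=2qe^{-qT}.
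\end{equation*}
For $s<T$, let $h=e^{2q(s-T)}$ and define $\uo$ by $A=A(s)$ and
\begin{equation}\label{outer}
\begin{gathered}
W=\frac{e^s}{1-h},\qquad \lambda=ps,\qquad x+x_0=\int_{-\infty}^sW\,ds,\\
u_1=(\tfrac12+\gamma)s+\tfrac12\omega(s),\qquad u_2=(\tfrac12+\gamma)s-\tfrac12\omega(s).
\end{gathered}
\end{equation}
Note that $x\to\infty$ as $s\to T$. A prime will denote $d/dx$.

\begin{lemma}\label{outlem}
The function $\uo$ solves $E=0$ and $P=0$ for $x>-x_0$. With $X=x+x_0$, it satisfies
\begin{equation}\label{outest}
e^s\leq X\leq W,\qquad\left|\frac1W-\frac1X\right|\leq e^{-T},\qquad\left|\frac{W'}W-\frac1W\right|\leq2qe^{-T}.
\end{equation}
\end{lemma}

\begin{proof}
The fiber metric $G$ is a geodesic in $s$ with squared speed $\nu$, and $s'=1/W$. So $E_1=E_2=E_3=0$. Next,
\begin{equation*}
W'=1+\frac{2qh}{1-h},\qquad WW''=\frac{4q^2h}{(1-h)^2}=\varepsilon^2e^{2\lambda}W^2,
\end{equation*}
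which gives $E_0=0$. These formulas also give $(W'+p)^2=q^2+WW''$, so
\begin{equation*}
4WP=WW''-2pW'-(W')^2+\nu=p^2-q^2+\nu=0.
\end{equation*}
Then $E_4=0$ by (\ref{bianchi}). The first estimate holds because $1/(1-h)$ is increasing and at least one. The others follow from
\begin{equation*}
\frac1W=e^{-s}-he^{-s},\qquad\frac{W'}W=\frac1W+2qhe^{-s},\qquad he^{-s}=e^{-T}e^{\nu(s-T)}\leq e^{-T}.\qedhere
\end{equation*}
\end{proof}

\section{Poisson equations on the orbit space}

In this section, we invert the linearization of $E$ at $\bu_{1/2}$. Fix two functions $J$ and $\rho$ that are positive in the interior of $\Sigma$ and depend smoothly on $\beta$. We take $J$ smooth, regular and positive away from the corners, with $J=|\eta|^2$ near the corners and $J=1$ for $x\geq1$. We take $\rho=e^{2U_2}$ for $x\leq1$ and $\rho=1$ for $x\geq2$. Set
\begin{equation*}
\mathcal{E}=J\,(E_0,\ E_1,\ E_2,\ \rho^{-1}E_3,\ E_4).
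\end{equation*}
For $\xi=(w,v_1,v_2,a,\mu)$, write $\hat\xi=(w,v_1,v_2,\rho a,\mu)$. Let $\mathcal{X}_j$ be the space of regular $C^{j,1/2}$ functions for which $e^{x/2}$ times the local $C^{j,1/2}$ norm is bounded, and denote its norm by $\|\cdot\|_j$. Finally, put $D_k=\Delta+kx^{-1}\partial_x$.

\begin{lemma}\label{smoothmap}
On $\{x\leq3\}$, the map $(\beta,\varepsilon^2,\xi)\mapsto\mathcal{E}(\bu_\beta+\hat\xi)$ is smooth from regular $C^{2,1/2}$ functions $\xi$ to regular $C^{0,1/2}$ functions.
\end{lemma}

\begin{proof}
Only $x\leq1$ needs attention. There, the equations for $\bu_\beta$ give
\begin{equation}\label{inner}
\begin{split}
E_0&=D_2w+|\nabla w|^2-\varepsilon^2e^{2\lambda_0+2\mu},\\
E_i&=D_1v_i+\nabla w\cdot\nabla(U_i+v_i)+(-1)^i\tfrac12Q,\qquad i=1,2,\\
\rho^{-1}E_3&=D_3a+4a\nabla U_1\cdot\nabla U_2+\nabla(w+2v_1-2v_2)\cdot(\nabla a+2a\nabla U_2),\\
E_4&=\Delta(2\mu+w)+\textstyle\sum_i\nabla(2U_i+v_i)\cdot\nabla v_i+\tfrac12Q,
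\end{split}
\end{equation}
with $Q=e^{2v_1-2v_2}x^2|\nabla a+2a\nabla U_2|^2$. By Lemma \ref{KNlem}, the functions $Je^{2\lambda_0}$, $J\nabla U_1\cdot\nabla U_2$ and $Jx^2|\nabla U_2|^2$ are smooth and regular. The remaining singular terms, after multiplication by $J$, are smooth multiples of $x^{-1}\partial_x$ or $\eta_i^{-1}\partial_{\eta_i}$ applied to components of $\xi$.
\end{proof}

Let $\mathcal{L}$ be the linearization of $\mathcal{E}$ at $\bu_{1/2}$, with $\varepsilon=0$. On a variation $(w,v_1,v_2,B,\mu)$ of $\bu$, its components are
\begin{equation}\label{lin}
\begin{split}
\mathcal{L}_0&=JD_2w,\\
\mathcal{L}_i&=J\left(D_1v_i+\nabla U_i\cdot\nabla w\right),\qquad i=1,2,\\
\mathcal{L}_3&=J\rho^{-1}x^{-1}e^{-4V}\mathrm{div}\left(xe^{4V}\nabla B\right),\\
\mathcal{L}_4&=J\left(\Delta(2\mu+w)+2\textstyle\sum_i\nabla U_i\cdot\nabla v_i\right).
\end{split}
\end{equation}

\begin{lemma}\label{index}
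The map $\xi\mapsto\mathcal{L}\hat\xi$ is Fredholm of index $-5$ from $\mathcal{X}_2^5$ to $\mathcal{X}_0^5$.
\end{lemma}

\begin{proof}
The system is triangular, so it suffices to show that each diagonal entry $L$ has index $-1$. Near $\partial\Sigma$, up to a constant factor and a smooth term of order zero, $L=JD_k$ for some $k\in\{0,1,2,3\}$.

Let $Y_k$ be the manifold obtained from $\Sigma\times S^k\times S^k$ by collapsing the $i$th sphere over $\bar I_i$. Regular functions are the $O(k+1)\times O(k+1)$-invariant functions on $Y_k$. On these, $D_k$ is the Laplacian of $\R^{k+1}\times\R$ near the arcs, and $JD_k$ is the Laplacian of $\R^{k+1}\times\R^{k+1}$ near the corners. On the end, $L$ is $\partial_x^2+\partial_y^2$ plus first order terms whose coefficients tend to zero. Hence $L$ differs by a compact operator from the Laplacian of an invariant metric on $Y_k$ with one cylindrical end.

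On invariant functions the indicial roots of this Laplacian are the integers. By the theory of Lockhart and McOwen \cite{LM}, in its H\"older form, it is Fredholm for the weight $e^{-x/2}$. It is injective, and its range consists of the functions with integral zero.
\end{proof}

The cokernel will be removed by varying $\uo$ and $\beta=\frac12+b$. The formal first order term of $\uo-\bk_\beta$ in the small parameters, at $\varepsilon=0$, is
\begin{equation*}
\begin{split}
\bl={}&\frac{x_0}x\left(1,\tfrac12,\tfrac12,0,-\tfrac14\right)+(0,0,0,A_0,0)\\
&+\left(0,\ \gamma-b+\tfrac12\sigma_1,\ \gamma+b-\tfrac12\sigma_1,\ \sigma_2,\ \gamma\right)\log x.
\end{split}
\end{equation*}
Let $\chi(x)$ be a smooth nondecreasing function with $\chi=0$ for $x\leq1$ and $\chi=1$ for $x\geq2$. A direct computation shows that $\bl$ is annihilated by (\ref{lin}) when $U_i$ is replaced by $\frac12\log x$ and $V$ by $0$. So $\mathcal{L}(\chi\bl)\in\mathcal{X}_0^5$ by Lemma \ref{KNlem}.

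These parameters do not account for the cokernel in the last component, so we add a multiplier $\tau$ for it. Write
\begin{equation*}
\bz=(\xi,x_0,\gamma,b,A_0,\tau)\in\mathcal{X}_2^5\times\R^5,\qquad\mathbf{n}=(0,0,0,0,\chi').
\end{equation*}

\begin{proposition}\label{iso}
The operator
\begin{equation*}
\Lambda\bz=\mathcal{L}\left(\hat\xi+\chi\,\bl|_{\sigma=0}\right)-\tau\mathbf{n}
\end{equation*}
is an isomorphism from $\mathcal{X}_2^5\times\R^5$ onto $\mathcal{X}_0^5$.
\end{proposition}

\begin{proof}
It has index zero by Lemma \ref{index}, so we only need injectivity. Suppose $\Lambda\bz=0$.

The function $w+\chi x_0/x$ is annihilated by $D_2$ and tends to zero at infinity. By the maximum principle on $Y_2$ it vanishes, so $x_0=0$ and $w=0$.

Next, $\mathrm{div}\left(x\nabla(v_i+(\gamma+(-1)^ib)\chi\log x)\right)=0$. Integration over $\Sigma$ gives $\gamma-b=\gamma+b=0$. Then $v_1=v_2=0$ by the maximum principle.

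The function $B=\rho a+A_0\chi$ satisfies $\mathrm{div}(xe^{4V}\nabla B)=0$. Multiply by $B$ and integrate by parts. There is no boundary term on $\partial\Sigma$, because $xe^{4V}B=x^{-1}e^{4U_1}B\,e^{-4U_2}x^2=xe^{2U_1}a$ there. There is none at infinity, because $\nabla B$ decays exponentially. So $B$ is constant. Since $B=0$ on $I_2$, we get $a=0$ and $A_0=0$.

Finally, $2\Delta\mu=\tau\chi'$. Integration gives $\tau=0$, and then $\mu=0$.
\end{proof}

\section{Solving the soliton equation}

In this section, we prove Theorem \ref{thin}. Fix $(\omega_*,A_*)\in\mathcal{C}$ and a small $\ell>0$, and put
\begin{equation*}
T_0=\tfrac43\log(1/\ell),\qquad\delta=1/T_0.
\end{equation*}
For a constant $R$ to be chosen, let $\mathcal{K}$ be the set of pairs $(\bz,T)$ with $\|\bz\|\leq R\delta$ and $\frac12T_0\leq T\leq2T_0$. We always take $\ell$ small in terms of $R$ and $\mathcal{C}$. Constants in $O(\cdot)$ may depend on $R$ and $\mathcal{C}$, but not on $\ell$.

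Given $(\bz,T)\in\mathcal{K}$, let $\beta=\frac12+b$. Let $\kappa_i$ be the value of
\begin{equation*}
U_i+v_i-\log x-\lambda_0-\mu
\end{equation*}
at the midpoint of $I_i$. Choose $\sigma$ so that the geodesic in (\ref{outer}) satisfies
\begin{equation}\label{endpt}
\omega(T)=\omega_*+\kappa_1-\kappa_2,\qquad A(T)=A_*e^{\kappa_2-\kappa_1}.
\end{equation}
Both of its endpoints lie in a bounded set depending only on $\mathcal{C}$. Hence
\begin{equation}\label{sig}
|\sigma|\leq C_1\delta
\end{equation}
with $C_1$ independent of $R$. We now define
\begin{equation}\label{glue}
\bu=\bu_\beta+\chi\,(\uo-\bk_\beta)+\hat\xi,
\end{equation}
and evaluate $\mathcal{E}$ with $\varepsilon=2qe^{-qT}$. Note that $p=-\frac14+O(\delta)$ and $q=\frac34+O(\delta)$.

\begin{lemma}\label{err}
On $\mathcal{K}$ we have $\|\mathcal{E}(\bu)-\mathcal{L}(\hat\xi+\chi\bl)\|_0=O(\delta^2)$.
\end{lemma}

\begin{proof}
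We first estimate $\uo$ on $x\geq1$. There $s\geq-1$, so $|s|\leq CW$. Since $p<0$, the quantities $\varepsilon^2e^{ 2ps}$ and $e^{-T}$ are $O(\delta^2)$. For $s\in[-1,T]$, the geodesic $(\omega(s),A(s))$ stays in a bounded set. Its velocity is $O(\delta)$, so its coordinate acceleration is $O(\delta^2)$ and its velocity equals $\sigma+O(\delta^2|s|)$. Together with $s'=1/W$ and (\ref{outest}), this gives
\begin{equation}\label{coef}
\uo'=(\bk_\beta+\bl)'+O(\delta^2)\qquad\text{in }C^1([1,\infty)).
\end{equation}
Here the second derivatives are controlled by $(1/W)'=-W'/W^2$ and $(\log W)''=\varepsilon^2e^{2ps}-(W'/W)^2$.

On $1\leq x\leq3$, both $s$ and $\log W$ equal $\log(x+x_0)+O(\varepsilon^2)$ with all derivatives. So $\uo-\bk_\beta=\bl+O(\delta^2)$ in $C^3$ there. The estimate on $\{x\leq3\}$ now follows from Lemma \ref{smoothmap} and Taylor's formula, because $\mathcal{E}(\bu_\beta)=0$ for every $\beta$ when $\varepsilon=0$.

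On $x\geq2$, we have $\mathcal{E}=E$ and $\bu=\uo+\zeta+\xi$, where $\zeta=\bu_\beta-\bk_\beta$. Write
\begin{equation*}
E(\bu)=\mathcal{A}\Delta\bu+\mathcal{B}(\nabla\bu,\nabla\bu)+\mathcal{N}(\bu).
\end{equation*}
Here $\mathcal{A}$ is a constant matrix, $\mathcal{B}$ is symmetric and bilinear with constant coefficients, and $\mathcal{N}$ collects the terms $Q$ and $\varepsilon^2e^{2\lambda}$. The $A$-component of $\zeta$ is zero, that of $\uo'$ is $O(\delta)$, and $\omega$ is bounded. Thus
\begin{equation*}
\mathcal{N}(\bu)-\mathcal{N}(\uo)=O(\delta^2e^{-x/2}).
\end{equation*}
Subtracting $E(\uo)=0$ and using (\ref{coef}), we obtain, in the local $C^{0,1/2}$ norms,
\begin{align*}
E(\bu)={}&\mathcal{A}\Delta\zeta+2\mathcal{B}(\nabla\bk_\beta,\nabla\zeta)+\mathcal{B}(\nabla\zeta,\nabla\zeta)\\
&+\mathcal{A}\Delta\xi+2\mathcal{B}(\nabla\bu_\beta,\nabla\xi)+2\mathcal{B}(\nabla\zeta,\nabla\bl)+O(\delta^2e^{-x/2}).
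\end{align*}
The first line vanishes, as $\bu_\beta$ and $\bk_\beta$ are both solutions with $\varepsilon=0$ and $A=0$. In the second line, replacing $\beta$ by $\frac12$ in $\bu_\beta$ and $\zeta$ costs $O(\delta^2e^{-x/2})$. What remains is $\mathcal{L}(\xi+\bl)$, since $\bl$ solves the linearized equation at $\bk_{1/2}$.
\end{proof}

\begin{proposition}\label{fixed}
If $R$ is large and $\ell$ is small, there is $(\bz,T)\in\mathcal{K}$ such that $\mathcal{E}(\bu)=\tau\mathbf{n}$ and
\begin{equation}\label{length}
\log\ell=(p-\tfrac12-\gamma)T+\tfrac12(\kappa_1+\kappa_2).
\end{equation}
\end{proposition}

\begin{proof}
Define a map on $\mathcal{K}$ by
\begin{equation*}
\tilde\bz=\bz-\Lambda^{-1}\left(\mathcal{E}(\bu)-\tau\mathbf{n}\right),\qquad
\tilde T=\frac{\log(1/\ell)+\frac12(\kappa_1+\kappa_2)}{\frac12+\gamma-p}.
\end{equation*}
By Proposition \ref{iso}, Lemma \ref{err} and (\ref{sig}), we have $\|\tilde\bz\|\leq C_2\delta+O(\delta^2)$ with $C_2$ independent of $R$. Also $\tilde T=T_0+O(1)$. With $R=2C_2$ and $\ell$ small, the map sends $\mathcal{K}$ into itself.

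Give $\mathcal{K}$ the topology in which $\xi$ converges in $C^2$ on compact sets. Then $\mathcal{K}$ is compact and convex. If $(\bz_j,T_j)\to(\bz,T)$, then $\Lambda\tilde\bz_j\to\Lambda\tilde\bz$ locally uniformly. Since $\Lambda$ is injective, every limit point of $\tilde\bz_j$ equals $\tilde\bz$. So the map is continuous, and it has a fixed point by the Schauder-Tychonoff theorem.
\end{proof}

From now on, $\bu$ is given by this fixed point. The function $\xi$ is smooth and regular. Indeed, suppose it is regular of class $C^{j,1/2}$ with $j\geq2$. Schauder estimates on the manifolds $Y_k$, applied to the equations (\ref{inner}) in the order listed, show in turn that $w$, $v_i$, $a$ and $\mu$ are of class $C^{j+1,1/2}$. On the end, interior estimates show that all derivatives of $\xi$ are $O(e^{-x/2})$.

We now show that the remaining equations hold.

\begin{lemma}\label{constraint}
We have $\tau=0$ and $P=0$. Moreover, $u_i-\log x-\lambda=\kappa_i$ along all of $I_i$.
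\end{lemma}

\begin{proof}
For $x\geq2$, the function $\bu$ differs from $\uo$ by $O(e^{-x/2})$ with all derivatives. Since $P$ vanishes for $\uo$, we get $P/W=O(e^{-x/2})$. By (\ref{outest}), $W\leq Ce^{x/4}$. So $P\to0$ as $x\to\infty$.

For $x\leq1$, we subtract the identity $P=0$ for $\bu_\beta$ and find
\begin{equation}\label{Pin}
\begin{split}
\frac PW={}&w_{zz}-2(\lambda_0+\mu)_zw_z-2\mu_z(\log x)_z+\sum_i(2U_i+v_i)_z\,v_{i,z}\\
&+\tfrac12e^{2v_1-2v_2}x^2(a_z+2aU_{2,z})^2.
\end{split}
\end{equation}
Near $I_i$, this equals $x^{-1}(v_i-\mu)_z+O(1)$. As $W=xe^w$ and $v_i-\mu$ is even in $x$, it follows that
\begin{equation}\label{Pbdry}
P=-\tfrac{\sqrt{-1}}2\,e^w\,\partial_y(v_i-\mu)\qquad\text{on }I_i.
\end{equation}
In particular, $\mathrm{Re}\,P=0$ there.

The quadratic differential $P\,dz^2$ does not depend on the conformal coordinate used to compute it. So near a corner we may use (\ref{Pin}) in the coordinates $(\eta_1,\eta_2)$, with $\lambda_0+\log|\eta|$ in place of $\lambda_0$. In these coordinates regular functions have gradient $O(|\eta|)$, and the right side of (\ref{Pin}) is $O(|\eta|/\eta_1+|\eta|/\eta_2)$. As $W=\eta_1\eta_2e^w$, the coefficient of the quadratic differential is $O(|\eta|^2)$. Since $|dz|=|\eta||d\eta|$, the function $P$ is bounded near the corners.

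By (\ref{bianchi}), $P_{\bar z}=-\frac14\tau\chi'W_z$. Integration in $y$ gives
\begin{equation*}
\frac d{dx}\int_0^{2\pi}\mathrm{Re}\,P\,dy=-\frac\tau4\,\chi'\int_0^{2\pi}W_x\,dy.
\end{equation*}
The integral on the left tends to zero both as $x\to0$ and as $x\to\infty$. On the support of $\chi'$ we have $W_x=1+O(\delta)>0$. Therefore $\tau=0$ and $P$ is holomorphic.

Now $\mathrm{Re}\,P$ is a bounded harmonic function that vanishes at infinity and at all boundary points except possibly two. So it vanishes, and $P$ is a constant, which must be zero. By (\ref{Pbdry}), $v_i-\mu$ is constant on $I_i$. The same identity applied to the proof of Lemma \ref{KNlem}, where $\lambda_{0,z}=\pm H_z$ and $U_i-\log x=\pm H$ on $I_i$, shows that $U_i-\log x-\lambda_0$ is constant there as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thin}]
By Lemmas \ref{red} and \ref{constraint}, the pair (\ref{ansatz}) solves the soliton equation over the interior of $\Sigma$. Give $\theta_i$ the period $2\pi e^{-\kappa_i}$ and collapse the $\theta_i$-circle over $\bar I_i$. The resulting manifold is $M_1$.

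We first check smoothness. Rescale the angles to have period $2\pi$. Near a corner,
\begin{equation*}
g=F_0\,(d\eta_1^2+d\eta_2^2)+F_1\eta_1^2\,(d\theta_1+F_3\eta_2^2\,d\theta_2)^2+F_2\eta_2^2\,d\theta_2^2,
\end{equation*}
where the $F_j$ are smooth functions of $(\eta_1^2,\eta_2^2)$ and $F_0,F_1,F_2>0$. For $i=1,2$, Lemma \ref{constraint} says that $F_i=F_0$ when $\eta_i=0$, so $F_i-F_0$ is divisible by $\eta_i^2$. Regard $(\eta_i,\theta_i)$ as polar coordinates on $\R^2\times\R^2$. The forms $\eta_i^2d\theta_i$ are smooth, and hence so is $g$. The same argument, with one pair of polar coordinates, applies along the arcs. The potential equals $v_1+v_2-w$ near $\partial\Sigma$ and is smooth too.

We next examine the end. For $\uo$, define $t$ by $\tanh(\varepsilon t/2)=e^{q(s-T)}$. Then
\begin{equation*}
dt=e^{\lambda}dx,\qquad T-s=\tfrac2qe^{-\varepsilon t}+O(e^{-3\varepsilon t}),\qquad\varepsilon t=2qe^{-T}x+O(1),
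\end{equation*}
where constants may now depend on $\ell$. Thus $\bu-\uo=O(e^{-2\varepsilon t})$ with all derivatives. It follows that $g$ is complete and asymptotic to the cylinder over the flat torus obtained by setting $s=T$. In particular, $r=t+O(1)$ and $|\mathrm{Rm}|\leq Ce^{-\varepsilon r}$.

For $\uo$ we also have $ds/dt=\varepsilon/(q\sinh\varepsilon t)$ and $W'=q\cosh\varepsilon t-p$. Hence its potential satisfies
\begin{equation*}
\frac{df}{dt}=(1+2\gamma-W')\frac{ds}{dt}=-\varepsilon\coth\varepsilon t+\frac{(q+2\gamma)\varepsilon}{q\sinh\varepsilon t}.
\end{equation*}
So on $M_1$ we have $f\to-\infty$ and
\begin{equation*}
S=\varepsilon^2-|\nabla f|^2=4\varepsilon^2\left(1+\frac{2\gamma}q\right)e^{-\varepsilon t}+O(e^{-2\varepsilon t}).
\end{equation*}
A complete steady soliton that is not Ricci flat has $S>0$, by \cite{C} and the strong maximum principle. This proves (ii).

The limiting torus is the product of a circle of length $2\pi e^{pT}$ and a $\T^2$-orbit of area
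\begin{equation*}
\mathrm{Area}=4\pi^2e^{(1+2\gamma)T-\kappa_1-\kappa_2}.
\end{equation*}
By (\ref{endpt}), the coordinate circles form a basis of shape $(\omega_*,A_*)$. Divide $g$ by $\mathrm{Area}$. By (\ref{length}), the circle now has length $\ell$. The constant $\varepsilon^2$ is multiplied by $\mathrm{Area}$. Since $T=T_0+O(1)$ and $\gamma$, $q-\frac34$ are $O(1/T_0)$, its new value is at most $Ce^{-T_0/2}=C\ell^{2/3}$.

It remains to prove (iii). Up to constant factors, $\bk_{1/2}$ is the metric
\begin{equation*}
dt^2+t^{4/3}(d\theta_1^2+d\theta_2^2)+t^{-2/3}dy^2.
\end{equation*}
Its curvature operator is diagonal with eigenvalues $\frac29t^{-2}$ and $-\frac49t^{-2}$. By Lemma \ref{KNlem}(b), the curvature operator of $\bu_{1/2}$ is invertible at some interior point. As $\ell\to0$, we have $\bu\to\bu_{1/2}$ in $C^2$ near that point. So the curvature operator of $g$ is invertible there for small $\ell$. The holonomy algebra contains its image and is therefore $\mathfrak{so}(4)$.
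\end{proof}

\section{Solitons asymptotic to a prescribed cylinder}

In this section, we deduce Theorem \ref{main} and Corollary \ref{cor}. The fundamental group of $M_1$ is that of $\Sigma\times\T^2$ modulo the two collapsed circles, so it is infinite cyclic. The universal cover $\tilde M$ is obtained by letting $y$ range over $\R$. The quotient of $\tilde M$ by $y\mapsto y+2\pi m$ has $2m$ corners and alternating collapsed circles, so it is $M_m$ by \cite{OR}.

\begin{proof}[Proof of Theorem \ref{main}]
Let $n\geq4$ and write $N=\R^{n-1}/\Gamma$, where the lattice $\Gamma$ has basis $\be_1,\dots,\be_{n-1}$. For each positive integer $j$, the vectors
\begin{equation*}
\ba_1=j\be_1+\be_2,\qquad\ba_2=j\be_2+\be_3,\qquad\ba_3=\be_1,\qquad\ba_i=\be_i\quad(i\geq4)
\end{equation*}
form another basis of $\Gamma$. Let $\Pi$ be the plane spanned by $\ba_1$ and $\ba_2$, and let $\alpha_j=|\ba_1\wedge\ba_2|$. As $j\to\infty$, we have $\alpha_j\to\infty$, and the shape of $(\ba_1,\ba_2)$ converges to that of $(\be_1,\be_2)$.

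Let $\be$ be the unit vector orthogonal to all $\ba_i$ with $i\neq3$ for which $d=\langle\ba_3,\be\rangle>0$. Then $d\leq|\be_1|$, and we have an orthogonal decomposition
\begin{equation*}
\R^{n-1}=\Pi\oplus\R\be\oplus\R^{n-4}.
\end{equation*}
For large $j$, apply Theorem \ref{thin} with the shape of $(\ba_1,\ba_2)$ and $\ell=d/(m\sqrt{\alpha_j})$, and multiply the metric by $\alpha_j$. The $\T^2$-orbit at infinity is then $\Pi/(\mathbb{Z}\ba_1+\mathbb{Z}\ba_2)$, and the $y$-circle has length $d/m$.

Let $\Gamma$ act on $\tilde M\times\R^{n-4}$ according to the above decomposition. The component in $\Pi$ acts through $\T^2$. The component $kd\,\be$, with $k\in\mathbb{Z}$, acts by $y\mapsto y+2\pi mk$. The last component acts by translation. This action preserves the metric and the potential. The vectors $\ba_1$ and $\ba_2$ act trivially, and the quotient of $\Gamma$ by them acts on the coordinates $(y,\R^{n-4})$ as a lattice. So the quotient space is a complete steady gradient Ricci soliton, and by construction it is asymptotic to $\R\times N$. Properties (ii) and, when $n=4$, (iii) are inherited from $M_1$.

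The $\T^2$-components of the action extend to a linear function of the coordinates $(y,\R^{n-4})$. They can therefore be removed by a diffeomorphism of $\tilde M\times\R^{n-4}$, and a shear removes the $\R^{n-4}$-component of $\ba_3$. Hence the quotient is diffeomorphic to $M_m\times\T^{n-4}$.

Finally, $0<\sup S\leq\varepsilon^2\leq C\ell^{2/3}/\alpha_j$, which tends to zero as $j\to\infty$. So infinitely many of these solitons are pairwise non-isometric.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Lift a soliton from Theorem \ref{thin} to $\tilde M$. Since $M_1$ is asymptotically cylindrical, it has bounded curvature and positive injectivity radius, and so does $\tilde M$. The scalar curvature is positive by (ii).

The closed boundary arcs of the orbit space of $\tilde M$ correspond to embedded two-spheres $Z_k$, $k\in\mathbb{Z}$. Consecutive spheres meet transversally in one point, and all other pairs are disjoint. Thus $Z_{4k}\cdot Z_{4l+1}$ is $\pm1$ for $k=l$ and zero otherwise. The classes of the spheres $Z_{4k}$ are therefore linearly independent in $H_2(\tilde M;\R)$.
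\end{proof}

\end{document}
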